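\documentclass[10pt]{amsart}
\usepackage{lmodern}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\frso}{\mathfrak{so}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\spc}{\mathrm{sp}}
\newcommand{\ctr}{\mathbin{\lrcorner}}

\newtheorem{defn}{Definition}[section]
\newtheorem{prop}[defn]{Proposition}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}
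\newtheorem{cor}[defn]{Corollary}
\numberwithin{equation}{section}

\title{\'Etale absolute Hodge classes on hyperk\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Deligne conjectured that all Hodge classes are absolute. We prove the \'etale form of this
conjecture, in all degrees, for all powers of every projective hyperk\"ahler manifold with
$b_2\ge 5$. It follows that the Kuga-Satake embedding of the full cohomology is $\ell$-adically
absolute, and that conjugate manifolds of this kind have isomorphic rational cohomology algebras.
\end{abstract}

\maketitle

\section{Introduction}

The Hodge structures on all cohomology groups of a compact hyperk\"ahler manifold $X$ are
controlled by the one on $H^2$. In particular, they embed into the cohomology of a power of the
Kuga-Satake torus \cite{KSV}, and Soldatenkov \cite{So1} used this embedding to describe
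the limit mixed Hodge structures of degenerations. The embedding is produced by representation
theory, and one would like to know that it has a meaning in algebraic geometry. A basic
test is Deligne's conjecture \cite{De1} that Hodge classes are absolute, i.e.\ that they remain
Hodge classes when the variety is conjugated by an automorphism of $\bbC$.

For tensors on $H^2(X)$ the conjecture is a theorem of Andr\'e \cite{An}, provided $b_2\ge 4$.
In all degrees it was proved for the four known deformation types by Soldatenkov \cite{So2} and
Floccari, Fu and Zhang \cite{FFZ}, starting from explicit members of these types.
For arbitrary $X$, Ito and Zou \cite{IZ}, building on work of Tang and Zou \cite{TZ}, have recently
proved the Mumford-Tate conjecture. This describes the action of the automorphisms of $\bbC$ that fix a
sufficiently large field of definition of $X$. It does not compare the rational cohomology of $X$
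with that of its other conjugates, which are not known to be deformation equivalent to $X$.

Our main result is Theorem \ref{thm_main}: if $X$ is projective and $b_2(X)\ge 5$, then every Hodge
class on every power of $X$ is absolute in \'etale cohomology with adelic coefficients.
Nothing is assumed about the deformation type. We deduce that Hodge classes on products
of such manifolds and abelian varieties, among them the Kuga-Satake embedding, are
$\ell$-adically absolute for every $\ell$ (Corollary \ref{cor_KS}). We also deduce that all conjugates of $X$
have the same rational cohomology algebra (Corollary \ref{cor_ring}), which fails for general projective
varieties \cite{Ch}. Deligne's definition has a de Rham component as well. We prove nothing about
that component, and we do not prove that the classes are motivated.

The key step takes place in characteristic $p$. Given a Lagrangian fibration $f\colon Y\to\bbP^n$,
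we lift $Y$ to characteristic zero in such a way that $f^*\OO(p)$ lifts but $f^*\OO(1)$ does not.
We show that the composition of $f$ with the Frobenius morphism of $\bbP^n$ then lifts to a
Lagrangian fibration (Proposition \ref{prop_lift}). A dimension count matches this fibration with
one on a deformation of the conjugate manifold, so that the action of Frobenius on cohomology
comes from an isomorphism of constructible complexes on complex projective space. Rationality of such an
isomorphism can be checked on the fibres (Proposition \ref{prop_crit}). De Cataldo, Maulik, Shen
and Zhang \cite{dCMSZ} used a similar specialization, in which the Hitchin map appears composed with
Frobenius, to study Galois conjugation of character varieties.

The existence of Lagrangian fibrations rests on recent preprints that prove the SYZ conjecture
\cite{EM}, \cite{OA1} and identify the base with $\bbP^n$ \cite{OA2}. These and the other facts about
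fibrations that we use are listed in section \ref{sec_facts}.

\section{Hodge classes and conjugate manifolds}

In this section we single out the Hodge classes that are not explained by $H^2$, and show
that their behavior under conjugation depends only on the deformation type.

\subsection{Invariant classes}
Hyperk\"ahler manifolds are assumed to be compact and simple. Let $X$ be one of dimension $2n$,
let $V=H^2(X,\bbQ)$, and let $q$ be the Beauville-Bogomolov-Fujiki form. The Lefschetz
$\mathfrak{sl}_2$-triples generate a graded Lie algebra of operators on $H^\bullet(X,\bbQ)$, and
the derived algebra of its degree zero part is $\frso(V,q)$, see \cite{Ve1}, \cite{LL}.
The latter acts by derivations, and its real points contain the Weil operator. The action integrates
to $\mathrm{Spin}(V,q)$, with $-1$ acting on $H^k$ as $(-1)^k$. This construction uses
only the graded algebra $H^\bullet$ and commutes with extension of scalars.

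\begin{defn}
The elements of $I^{r,j}(X)=H^{2j}(X^r,\bbQ)^{\frso(V,q)}$ are called invariant classes.
\end{defn}

Invariant classes are of type $(j,j)$. Fix a finite non-empty set of primes $S$ and put
$\Lambda=\prod_{\ell\in S}\bbQ_\ell$. If $U$ is a $\bbQ$-vector space, an element of $U\otimes\Lambda$
is called rational if it lies in $U$. Note that this includes independence of $\ell$. Every isomorphism of
graded $\Lambda$-algebras $H^\bullet(X,\Lambda)\to H^\bullet(X',\Lambda)$ maps
$I^{r,j}(X)\otimes\Lambda$ onto $I^{r,j}(X')\otimes\Lambda$.

\begin{defn}
Such an isomorphism is called admissible if it maps $I^{r,j}(X)$ onto $I^{r,j}(X')$ for all $r$ and $j$.
\end{defn}

\begin{lem}\label{lem_path}
In a smooth projective family of hyperk\"ahler manifolds over a connected complex variety,
parallel transport along any \'etale path is admissible.
\end{lem}
\begin{proof}
This is clear for topological paths, which are dense among \'etale paths. The spaces $I^{r,j}$ form
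a polarizable variation of Hodge structures of type $(j,j)$ with an integral lattice. Its monodromy is
finite, so every \'etale path acts on it in the same way as some topological path.
\end{proof}

\subsection{Conjugation}
For a smooth projective variety $Y$ and $\sigma\in\Aut(\bbC)$ let $Y^\sigma=Y\otimes_{\bbC,\sigma}\bbC$.
The projection $Y^\sigma\to Y$ is an isomorphism of schemes, and pull-back gives an isomorphism
$H^{2j}(Y,\bbA_f(j))\to H^{2j}(Y^\sigma,\bbA_f(j))$, written $\alpha\mapsto\alpha^\sigma$.
Conjugates of projective hyperk\"ahler manifolds are hyperk\"ahler.

\begin{defn}
A Hodge class $\alpha\in H^{2j}(Y,\bbQ(j))$ is \'etale absolute if $\alpha^\sigma$ is a Hodge class in
$H^{2j}(Y^\sigma,\bbQ(j))$ for every $\sigma\in \Aut(\bbC)$. It is $\ell$-adically absolute if the same holds for the
$\ell$-adic component of $\alpha^\sigma$.
\end{defn}

\begin{thm}[Deligne \cite{De1}, Andr\'e \cite{An}]\label{thm_andre}
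Consider a tensor product of cohomology groups of abelian varieties and of second cohomology groups of
projective hyperk\"ahler manifolds with $b_2\ge 4$. Every Hodge class in it is \'etale absolute.
\end{thm}

We say that $\sigma$ is \emph{good} for $X$ if conjugation with coefficients in $\Lambda$ maps
$I^{r,j}(X)(j)$ onto $I^{r,j}(X^\sigma)(j)$ for all $r$ and $j$. The next lemma is a version
of the deformation principles of \cite{De1} and \cite{So2}.

\begin{lem}\label{lem_def}
Let $X$ and $X'$ be deformation equivalent projective hyperk\"ahler manifolds with $b_2\ge4$.
If $\sigma$ is good for $X$, then it is good for $X'$.
\end{lem}
\begin{proof}
Conjugation takes \'etale paths to \'etale paths. So by Lemma \ref{lem_path} the claim holds
for fibres of a connected algebraic family. It then holds for fibres of a connected polarized analytic family,
since locally such a family is pulled back from a Hilbert scheme.

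Consider the connected space of pairs $(Y,\omega)$, where $Y$ lies in a fixed component of the marked
moduli space and $\omega$ is a K\"ahler class. Pairs with rational $\omega$ are dense, so it is enough
to show that goodness is constant on those lying near a given pair $(Y,\omega)$. Choose a
K\"ahler class $\omega'$ not proportional to $\omega$, and a small ball $U$ in the Kuranishi space of $Y$.
Let $U_h\subset U$ be the locus where a class $h$ is of type $(1,1)$. The hypersurfaces $U_\omega$ and
$U_{\omega'}$ are smooth and transversal at $Y$. Hence for rational $h$ near $\omega$ and $h'$ near $\omega'$
the loci $U_h$ and $U_{h'}$ are connected, carry polarized families, and meet. Fixing $h'$ and varying
$h$ proves the claim.
\end{proof}

\section{Rational structures on the cohomology of Lagrangian fibrations}

In this section we work over $\bbC$ and write $\bbP=\bbP^n$. A \emph{fibration} is a surjective
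morphism $f\colon Y\to\bbP$ with connected fibres, where $Y$ is a projective hyperk\"ahler
manifold of dimension $2n$ with $b_2\ge 5$. We denote by $\varpi$ the symplectic form, by $\eta$ the class of
$f^*\OO(1)$, and by $\VV$ the local system $R^1f_*\bbQ$ over the locus of smooth fibres.
The \emph{discriminant} $\Delta(f)$ is the reduced divisor formed by the codimension one components
of the locus where the cohomology sheaves of $Rf_*\bbQ$ are not locally constant.

\subsection{Known results}\label{sec_facts}
We will use the following facts.
\begin{enumerate}
\item[(F1)] Every deformation class with $b_2\ge5$ contains a manifold with a fibration.
Indeed, $q$ is isotropic by Meyer's theorem, nef isotropic line bundles are semiample \cite{EM}, \cite{OA1},
Lagrangian fibrations deform to projective ones \cite{Ma3}, and the base is then $\bbP$ \cite{OA2}.

\item[(F2)] A fibration is flat with Lagrangian fibres \cite{Ma1}. A local holomorphic 1-form $\alpha$ on $\bbP$ defines a
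vertical vector field $\xi_\alpha=\varpi^{-1}(f^*\alpha)$. For an ample class $\omega$, the map
$\alpha\mapsto\xi_\alpha\ctr\omega$ induces an isomorphism of algebras $\Omega^\bullet_\bbP\simeq R^\bullet f_*\OO_Y$ \cite{Ma2}.

\item[(F3)] There are no multiple fibres in codimension one, and $\eta$ is primitive \cite{KOS}, \cite{KV}.

\item[(F4)] The period map of $\VV$ is either generically immersive or constant \cite{Ba}. In the first case $\VV$ is
absolutely irreducible. In the second case $\VV^{1,0}$ and $\VV^{0,1}$ are irreducible local systems \cite{Va}.

\item[(F5)] For $c\in\bbC$ the form $\varpi+cf^*\omega_{\mathrm{FS}}$ is holomorphic symplectic for a new complex structure on $Y$.
The map $f$ remains holomorphic and its smooth fibres do not change \cite{Ve2}. The new complex structure is
K\"ahler \cite{SV}. We call the result a \emph{twist} of $f$.

\item[(F6)] There is a semisimple element of $\frso(H^2(Y,\bbQ),q)$ with eigenspaces $H^k_a\subset H^k(Y,\bbQ)$, $a\in\frac12\bbZ$,
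such that the perverse filtration of $f$ is $P_iH^k=\bigoplus_{a\le i-k/2}H^k_a$ \cite{SY}.
One has $\mathrm{gr}^P_1H^2=\eta^\perp/\eta$. By the decomposition theorem, this Hodge structure is the direct sum
of $IH^1(\bbP,\VV)$ and a summand of type $(1,1)$.
\end{enumerate}

\subsection{Cohomology of the fibres}
By the decomposition theorem \cite{BBD} we have
$$Rf_*\bbQ[2n]\simeq\bigoplus_{i,Z}\mathcal{P}_{i,Z}[-i],$$
where $Z\subset\bbP$ is irreducible and $\mathcal{P}_{i,Z}$ is the intersection complex of a local system on an
open part of $Z$. The following lemma is a form of Ng\^o's freeness theorem \cite{Ng}. For a general
treatment in the setting of Lagrangian fibrations see \cite{dCKS}. We give a direct proof of what we need.

\begin{lem}\label{lem_fibre}
Let $Z\subset\bbP$ be irreducible of dimension $d$, and let $F$ be the reduced fibre over a general point $z\in Z$.
Let $N^\bullet\subset H^\bullet(F,\bbQ)$ be the sum of the stalks at $z$ of the summands with support $Z$.
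\begin{enumerate}
\item The space $H^1(F,\bbQ)$ consists of the local monodromy invariants of $\VV$ at $z$, and its dimension is at least $2d$.
\item For every $e$, the cup product gives an injective map
$$N^e\to\Hom\big(\textstyle\bigwedge^{2n-e}H^1(F,\bbQ),\,H^{2n}(F,\bbQ)\big).$$
\end{enumerate}
\end{lem}
\begin{proof}
The stalk of $\mathcal{P}_{i,Z}$ lies in $H^{2n+i-d}(F)$. So it vanishes for $i>d$, and by relative hard Lefschetz
also for $i<-d$. Thus $N^\bullet$ is concentrated in degrees from $2n-2d$ to $2n$. The same bound shows that
summands with support different from $\bbP$ do not contribute to $R^1f_*\bbQ$. This gives the first assertion of (1).

Let $U$ be a small ball around $z$ and $\tilde U=f^{-1}(U)$, so that $H^\bullet(\tilde U)=H^\bullet(F)$.
The vector fields $\xi_\alpha$, $\alpha\in\Omega^1(U)$, are complete and commute. Let $G$ be the Zariski closure in
$\Aut^0(F)$ of the group generated by their flows. The maximal connected affine subgroup of $G$ has a fixed point
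$x\in F$ by Borel's theorem. Then $A=Gx$ is an abelian variety, and the $\xi_\alpha$ restrict to constant vector fields
on it. As $z$ is general, the image of $df_x$ contains $T_zZ$, so these restrictions span a space of dimension at least $d$.
The classes $\xi_\alpha\ctr\omega$ show that $H^1(F,\OO)\to H^1(A,\OO)$ has rank at least $d$.
This map factors through the graded piece of degree zero of the Hodge filtration on $H^1(F,\bbC)$. Hence the image $E$ of
$H^1(F,\bbQ)\to H^1(A,\bbQ)$ is a Hodge substructure of dimension at least $2d$. This proves (1).

By (F2), the image of a class $a\in H^1(\tilde U,\bbQ)$ in $H^1(\tilde U,\OO)$ equals $\xi_\alpha\ctr\omega$ for some $\alpha$.
On a smooth fibre, and also on $A$, the real flow of $\xi_\alpha$ is the translation flow in the direction of the homology class
$\omega$-dual to $a$. If $a$ is integral and sufficiently divisible, the time one map is the identity on the smooth fibres,
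hence everywhere. We get a circle action on $\tilde U$ over $U$, and thus a derivation $\iota_a$ of degree $-1$
on $H^\bullet(\tilde U,\bbQ)$. Computing on the orbit of $x$, we see that $\iota_a(a')$ is the polarization pairing of $a|_A$ and $a'|_A$.
This pairing is non-degenerate on $E$. So there are classes $a_1,\dots,a_{2d}$ and rational linear combinations
$\iota_1,\dots,\iota_{2d}$ of such derivations that satisfy $\iota_\mu a_\nu+a_\nu\iota_\mu=\delta_{\mu\nu}$ as operators.

The support and cosupport conditions for intersection complexes show that $N^\bullet$ is the image of
$H^\bullet_{f^{-1}(Z)}(\tilde U)\to H^\bullet(\tilde U)$. It is therefore an ideal preserved by all $\iota_\mu$.
Suppose that $y\in N^e$, $e<2n$, is annihilated by $H^1(F)$. Then $y=a_1\cdots a_{2d}\,\iota_{2d}\cdots\iota_1y$.
But $\iota_{2d}\cdots\iota_1y\in N^{e-2d}=0$, so $y=0$. Now (2) follows by descending induction on $e$.
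\end{proof}

\begin{prop}\label{prop_crit}
Let $f\colon Y\to\bbP$ and $f'\colon Y'\to\bbP$ be fibrations and $\Phi\colon Rf_*\Lambda\to Rf'_*\Lambda$ an isomorphism. Assume that:
\begin{enumerate}
\item $\Phi$ induces algebra homomorphisms on the cohomology of the total spaces and of all fibres;
\item $\Phi$ is rational on $H^{2n}$ of all fibres;
\item $\Phi$ is rational on $H^1$ over some point where both fibres are smooth.
\end{enumerate}
Then the induced isomorphism $H^\bullet(Y,\Lambda)\to H^\bullet(Y',\Lambda)$ is admissible.
\end{prop}
\begin{proof}
By (3) and Lemma \ref{lem_fibre}(1), $\Phi$ is rational on $H^1$ of every fibre. It preserves the subspaces
$N^\bullet\otimes\Lambda$, and it is rational on them by (1), (2) and Lemma \ref{lem_fibre}(2).
A morphism of intersection complexes with support $Z$ is determined by its stalk at a general point of $Z$.
Hence $\Phi$ is rational on the perverse cohomology sheaves, and so on $\mathrm{gr}^PH^\bullet(Y)$.

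Give $H^{2j}(Y^r)$ the tensor product filtration. By (F6), the space $I^{r,j}(Y)$ lies in $P_j$ and injects into $\mathrm{gr}^P_j$,
and the same is true for $Y'$. If $\alpha\in I^{r,j}(Y)$, then $\Phi(\alpha)$ lies in $I^{r,j}(Y')\otimes\Lambda$ and has
rational image in $\mathrm{gr}^P_j$. So it is rational.
\end{proof}

\subsection{General fibrations}
We call a fibration \emph{general} if all endomorphisms of the rational Hodge structure $\eta^\perp/\eta$ are scalars.
Then $Y$ has Picard number two, and $\eta^\perp/\eta=IH^1(\bbP,\VV)$. Twists do not change $\eta^\perp/\eta$.

\begin{lem}\label{lem_irr}
For a general fibration, the period map of $\VV$ is generically immersive and $\VV$ is absolutely irreducible.
\end{lem}
\begin{proof}
By (F4) we have to exclude a constant period map. In that case the monodromy is finite.
If $\VV^{1,0}\not\simeq\VV^{0,1}$, then $\mathrm{End}(\VV)$ is an imaginary quadratic field. It acts on $IH^1(\bbP,\VV)$
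by Hodge endomorphisms, which is impossible. So $\VV^{1,0}\simeq\VV^{0,1}$.

Since $H^1(Y,\bbQ)=0$, the local system $\VV$ is non-trivial. Hence it has non-trivial local monodromy $\tau$ around some prime divisor $D$.
By Lemma \ref{lem_fibre}(1), exactly one eigenvalue of $\tau$ on $\VV^{1,0}$ differs from $1$. It is real, so it equals $-1$.
The components of $f^{-1}(D)$ are orthogonal to $\eta$, hence their classes are proportional to $\eta$. By Zariski's lemma
$f^{-1}(D)$ is irreducible, and by (F3) it is reduced.

Thus $f$ has a section over an \'etale neighborhood $U$ of a general point of $D$. After shrinking $U$ in the \'etale topology, $Y_U$ is birational
to $Q=(U'\times A)/\tau$, by a map that is an isomorphism over $U\setminus D$. Here $U'\to U$ is a double cover branched along $D$,
and $\tau$ acts on the abelian variety $A$ as a reflection. The variety $Q$ has transversal $A_1$ singularities, and the pull-back of $D$
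to it is $2E$ with $E$ prime. If $\varpi^n$ vanished along $E$, it would vanish along every divisor lying over $D$, because
$Q$ is canonical. This is false for $f^{-1}(D)$. So $\varpi^n$ does not vanish along $E$, and since $Y$ is smooth, $E$ is a divisor on $Y_U$.
This contradicts the reducedness of $f^{-1}(D)$.
\end{proof}

The next statement is close to the boundedness theorems of \cite{EFGMS}. We need the additional
information that the discriminant determines a member of the family up to finite ambiguity.

\begin{prop}\label{prop_bounded}
Fix a deformation class with $b_2\ge5$. There is a finite non-empty collection of families of fibrations on manifolds in this class,
over smooth irreducible $\Qbar$-varieties $T_i$, such that:
\begin{enumerate}
\item every general fibration on a manifold in this class has a twist isomorphic over $\bbP$ to a member of one of the families;
\item the discriminant defines a finite \'etale morphism $\delta_i\colon T_i\to H_i$ onto a locally closed subvariety $H_i\subset|\OO_\bbP(d_i)|$.
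\end{enumerate}
\end{prop}
\begin{proof}
Let $f$ be general and let $e>0$ generate $q(\eta,H^2(Y,\bbZ))$. As $\eta$ is primitive, $e$ divides the discriminant of $q$.
Choose an integral class $h$ with $q(h,\eta)=e$ and $0<q(h)\le2e$. It is of type $(1,1)$ on one of the twists. That twist is projective by
Huybrechts' criterion, and its Picard lattice is $\langle\eta,h\rangle$. There are finitely many possibilities for this lattice.
The class $\eta$ is nef, and the walls of the ample cone are orthogonal to classes whose squares are bounded in terms of the deformation type \cite{AV}.
So $h+m\eta$ is ample for some $m$ depending only on the deformation type. By Matsusaka's theorem a fixed multiple of it is very ample.

Embed the twists by the corresponding complete linear systems. The graphs of the fibrations then lie in finitely many Hilbert schemes.
We obtain a $\Qbar$-scheme $T$ of finite type, carrying a family of fibrations in our class that satisfies (1).
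By (F1) we may assume that $T$ is non-empty. After stratifying $T$, the discriminant is a morphism $\delta$ on each stratum,
and the local systems $\VV_t$ are restrictions of one local system on the complement of the universal discriminant.

Let $C$ be a connected component of a fibre of $\delta$ that contains a general fibration. We claim that all members of $C$ are isomorphic over $\bbP$.
The local system $\VV_t$ does not depend on $t\in C$. It is absolutely irreducible, so it underlies only one polarizable rational variation of Hodge structures
of weight one \cite{De4}. Therefore the Hodge structure $IH^1(\bbP,\VV_t)$ is constant, and it equals $\eta^\perp/\eta$ for dimension reasons.
Hence all members of $C$ are general, and their periods are locally constant. By the local Torelli theorem, near a point $t_0\in C$ we have
$Y_t=Y_{t_0}$ and $f_t=g_t\circ f_{t_0}$, where $g_t\in\Aut(\bbP)$ depends continuously on $t$ and $g_{t_0}=1$.
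The fibres of $f_{t_0}$ over $z$ and $g_t^{-1}(z)$ are isogenous. Since isogeny classes are countable and the period map is generically immersive, $g_t=1$.
This proves the claim.

By noetherian induction there is a constructible subset of $T$ that meets each connected component of each fibre of $\delta$
in a non-empty finite set. By the claim it still satisfies (1), and a suitable stratification of it satisfies (2).
\end{proof}

\section{Lifting a fibration composed with the Frobenius morphism}

In this section $k$ is an algebraically closed field of characteristic $p>2$ and $W=W(k)$.
We denote by $\phi\colon\bbP_k\to\bbP_k$ the $k$-morphism $(z_0:\ldots:z_n)\mapsto(z_0^p:\ldots:z_n^p)$.

\begin{prop}\label{prop_lift}
Let $\YY$ be smooth and projective over $W[[t]]$, with closed fibre $Y$. Let $f\colon Y\to\bbP_k$ be a flat morphism and $L=f^*\OO(1)$. Assume that:
\begin{enumerate}
\item $R^\bullet f_*\OO_Y\simeq\Omega^\bullet_{\bbP_k}$ as graded algebras;
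\item $L$ lifts over $W[[t]]/(t)$, but not over $k[t]/(t^2)$;
\item $L^p$ does not lift over $k[[t]]$.
\end{enumerate}
Then $W[[t]]$ has a quotient $R$ that is a discrete valuation ring finite and flat over $W$, such that
$\phi\circ f$ lifts to a flat morphism $f_1\colon\YY_R\to\bbP_R$. Over $R[1/p]$ the morphism $f_1$ is surjective with geometrically connected fibres.
\end{prop}
\begin{proof}
\emph{Step 1: the line bundle.} By (1), the odd cohomology of $\OO_Y$ vanishes, and $H^2(Y,\OO_Y)=H^1(\bbP_k,R^1f_*\OO_Y)$ is one-dimensional.
So lifts of line bundles are unique, and the locus where $L^p$ lifts is defined by one equation $h\in W[[t]]$, as in \cite{De2}.
By (2) we have $h=th'$. The obstruction to extending $L$ from $W$ to $W[t]/(t^2)$ is $t\cdot o$, where $o$ lies in the free rank one module
$H^2(\YY_W,\OO)$. By (2), $o$ is a generator. The obstruction for $L^p$ is $pt\cdot o$. Hence $(h,t^2)=(pt,t^2)$, and $h'(0)$ is $p$ times a unit.
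By (3), $h'$ is not divisible by $p$. The Weierstrass preparation theorem shows that $h'$ is an Eisenstein polynomial times a unit.
So $R=W[[t]]/(h')$ is a discrete valuation ring with uniformizer $t$, and $L^p$ lifts to a line bundle $\LL$ on $\YY_R$.

\emph{Step 2: the Bockstein operator of $\OO$.} Let $\kappa\in H^1(Y,T_Y)$ be the Kodaira-Spencer class of $\YY$ over $k[t]/(t^2)$. Consider the morphism
$$\Omega^1_{\bbP_k}\to R^1f_*\OO_Y,\qquad\alpha\mapsto\kappa\ctr f^*\alpha.$$
On $H^1$ it sends $c_1(\OO(1))$, up to sign, to the obstruction $\kappa\ctr c_1(L)$, which is non-zero. The bundle $\Omega^1_{\bbP_k}$ is simple,
so by (1) this morphism is an isomorphism. We use its exterior powers to identify $\Omega^\bullet_{\bbP_k}$ with $R^\bullet f_*\OO_Y$.

Let $U=\{z_0\ne0\}$. The lift of $Y$ over $R/(t^2)$ defines a Bockstein operator $\beta$ on $H^\bullet(f^{-1}(U),\OO)=\Omega^\bullet(U)$.
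It is a derivation of degree one, and $\beta^2=0$ because the lift extends over $R$. The homomorphism $W[[t]]\to R/(t^2)$, $t\mapsto0$, gives a second
lift of $Y$, which differs from the first by $\kappa$. The morphism $f$ extends to the second lift, because $L$ does and $H^1(Y,L)=0$.
So for $g\in\OO(U)$ the obstruction to extending $f^*g$ to the first lift is $\kappa\ctr f^*dg$.
In other words $\beta(g)=dg$, with a suitable sign convention. It follows that $\beta$ is the de Rham differential.

\emph{Step 3: the sections.} We have $pt=t^2=0$ in $R/(t^2)$. So the $p$-th power of a function on $\YY_{R/(t^2)}$ depends only on its reduction modulo $t$.
The $p$-th powers of the transition functions of $L$ therefore define a lift of $L^p$, and $z_0^p$ lifts to a section of it.
By uniqueness this lift is $\LL/t^2\LL$.

Let $m\ge1$. By (1) and Bott's formulas, $H^i(Y,L^{pm})=H^0(\bbP_k,\Omega^i(pm))$. Restricting to $U$ and using the trivialization $z_0^{pm}$,
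we see from Step 2 that the Bockstein complex of $\LL^m$ is the complex of global sections of the de Rham complex
$\Omega^\bullet\otimes\phi^*\OO(m)$ of the canonical connection. The terms of the latter have no higher cohomology. By Cartier's theorem, its
direct image under $\phi$ has cohomology sheaves $\Omega^i(m)$. Now $H^j(\bbP_k,\Omega^i(1))=0$ unless $i=j=0$. So for $m=1$ the Bockstein
complex is exact in positive degrees, and its $H^0$ is spanned by $z_0^p,\dots,z_n^p$.

Represent $R\Gamma(\YY_R,\LL)$ by a minimal complex $(C^\bullet,t\partial)$ of finite free $R$-modules. The reduction of $(C^\bullet,\partial)$ modulo $t$
is the Bockstein complex. By Nakayama's lemma $H^1(C^\bullet,\partial)=0$, so all the $z_j^p$ lift to sections of $\LL$.
These sections have no common zeros and define $f_1$. It is flat and surjective, since $\phi\circ f$ is.
Finally, $H^0(\LL^m)/t$ embeds into the kernel of the Bockstein operator, which has dimension $h^0(\bbP_k,\OO(m))$.
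As this holds for all $m$, we have $f_{1*}\OO=\OO$ over $R[1/p]$.
\end{proof}

\section{Absolute Hodge classes on hyperk\"ahler manifolds}

In this section $X$ is a projective hyperk\"ahler manifold with $b_2(X)\ge5$. We first show that Frobenius
elements are good for $X$, and then pass to all automorphisms of $\bbC$.

\subsection{Frobenius elements}
We call $\sigma\in\Aut(\bbC)$ a Frobenius element at $p$ if it preserves a place of $\Qbar$ above $p$ and acts as $x\mapsto x^p$ on the residue field.

\begin{prop}\label{prop_frob}
For all but finitely many $p$, every Frobenius element at $p$ is good for $X$.
\end{prop}
\begin{proof}
\emph{Step 1: spreading out.} Take the families of Proposition \ref{prop_bounded}, numbered so that the pair $(d_0,\dim H_0)$ is
lexicographically maximal. Let $\overline H_i$ be the closure of $H_i$ in the linear system. The members of $T_0$ are embedded by complete linear systems,
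so $T_0$ maps to a smooth irreducible open part $\NN$ of a Hilbert scheme, whose period map to the polarized period domain is a submersion.

Choose models of all these objects over $\OO_E[1/M]$, where $E$ is a Galois number field and $M$ is divisible by $2$ and by the primes in $S$.
For $M$ divisible enough, the bases and the families are smooth, the fibrations are flat, $H_i$ is open in $\overline H_i$, and $\delta_i$ is finite \'etale.
We increase $M$ and choose an open subscheme $H\subset H_0$ with non-empty fibres, such that the following holds for
$T=\delta_0^{-1}(H)$ and all $\tau\in\Gal(E/\bbQ)$.
\begin{enumerate}
\item[(a)] Each geometric member $f$ of $T$ satisfies condition (1) of Proposition \ref{prop_lift}. Its general fibre is an abelian variety,
and its discriminant, defined using $Rf_*\Lambda$, is given by $\delta_0$. The bundle $f^*\OO(1)$ is obstructed along some tangent vector to the fibre of $\NN$.

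\item[(b)] The geometric generic members of the fibres of $\NN$ have Picard number one.

\item[(c)] If $d_i=d_0$, then $H^\tau$ is either disjoint from $\overline H_i$ or an open subscheme of $H_i$.

\item[(d)] In the latter case consider the two complexes $Rf_*\Lambda$ on $\bbP\times B$, where $B=T^\tau\times_{H_i}T_i$.
The formation of $R\mathcal{H}om$ between them commutes with base change on $B$. \'Etale locally on $B$, there is a stratification of $\bbP\times B$
whose strata are smooth over $B$ with non-empty geometrically connected fibres, such that both complexes have lisse cohomology on the strata
and both fibrations are smooth over the open stratum.
\end{enumerate}
Conditions (a) and (d) hold generically, by (F2), the local Torelli theorem and generic base change \cite{De3}. Condition (c) can be arranged because
$\dim H_i\le\dim H_0$ when $d_i=d_0$. For (b), note that no open subgroup of the geometric $\ell$-adic monodromy group of $\NN_\bbC$ fixes a
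non-zero primitive class in $H^2$. For fixed $\ell$, this group is the same in almost all characteristics, by specialization of the tame fundamental group.

Let $\sigma$ be a Frobenius element at $p\nmid M$, let $k$ be the residue field of the corresponding place, and put $W=W(k)$ and $\tau=\sigma|_E$.
Identify $\bbC$ with an algebraic closure of $W[1/p]$, compatibly with this place. Choose a point $y\in T(k)$, with fibration $f\colon Y_k\to\bbP_k$,
and lift it to an integral point of $T(\Qbar)$, with manifold $Y$. Then $Y^\sigma$ is a member of $T^\tau$, and its reduction is
$f^{(p)}\colon Y_k^{(p)}\to\bbP_k$. The relative Frobenius $\Fr\colon Y_k\to Y_k^{(p)}$ is a universal homeomorphism and satisfies
$f^{(p)}\circ\Fr=\phi\circ f$. Consider the isomorphism
\begin{equation}\label{eq_frob}
H^\bullet(Y^\sigma,\Lambda)\simeq H^\bullet(Y_k^{(p)},\Lambda)\xrightarrow{\ \Fr^*\ }H^\bullet(Y_k,\Lambda)\simeq H^\bullet(Y,\Lambda).
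\end{equation}
The absolute Frobenius acts trivially on cohomology with constant coefficients. So (\ref{eq_frob}) sends $\alpha^\sigma$ to $p^j\alpha$ for
$\alpha\in H^{2j}(Y^r,\Lambda(j))$. By Lemma \ref{lem_def} it is enough to prove that (\ref{eq_frob}) is admissible.

In doing so we may replace $Y$ by any other lift of $Y_k$ in $\NN$. Indeed, let $\hat\OO$ be the completed local ring of $\NN_W$ at the image of $y$.
Both lifts are points of the connected scheme $\Spec(\hat\OO\otimes_W\bbC)$, over which the cohomology sheaves are constant. So the identification through
$Y_k$ is parallel transport along an \'etale path, and Lemma \ref{lem_path} applies. Likewise we may replace $Y^\sigma$ by any other lift of $y^{(p)}$ in $T^\tau$.

\emph{Step 2: the first lift.} Write $\hat\OO=W[[u_1,\dots,u_s,v]]$, where $u_\nu$ and $v$ are rational functions on $\NN$ defined over $\Qbar$.
By (a) we may assume that the locus where $L=f^*\OO(1)$ lifts is given by an equation $v=\psi(u)$. By (b), the equation $h$ of the locus where $L^p$ lifts is
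non-zero modulo $p$. Choose integers $e_\nu\ge2$ such that $h(v^{e_1},\dots,v^{e_s},v)\ne0$ modulo $p$.
For any $c_1,\dots,c_s\in pW$, the function $t=v-\psi(u)$ is a coordinate on the formal curve $u_\nu=c_\nu+v^{e_\nu}$, and Proposition \ref{prop_lift}
applies to this curve. We get a lift $f_1\colon\YY_1\to\bbP_R$ of $\phi\circ f$. Its fibre $Y_1\to\bbP$ over $\bbC$ is a fibration.

Consider the points of $\NN_\bbC$ where the Picard number is at least three, or where it is two and the transcendental Hodge structure has a non-scalar endomorphism.
Since $b_2\ge5$, they lie in countably many subvarieties of codimension at least two, all defined over one countable field containing $\Qbar$.
Choose the $c_\nu$ algebraically independent over that field. Since $s=\dim\NN_\bbC-1$, the fibration on $Y_1$ is then general.
By Proposition \ref{prop_bounded} it has a twist $Y'\to\bbP$ given by a point $y'\in T_i(\bbC)$ for some $i$. The two have the same discriminant $\Delta_1=\delta_i(y')$.
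Below we replace $R$ by finite extensions when needed.

\emph{Step 3: the second lift.} Put $K_1=Rf_{1*}\Lambda$. As $\YY_1$ is smooth and proper over $R$, the restriction $K_{1,k}$ is the complex of nearby cycles of $K_{1,\bbC}$.
It is identified with $Rf^{(p)}_*\Lambda$ by $\Fr^*$.

The stalks of $K_1$ at geometric generic points of $\bbP_k$ and of $\bbP_R$ are both exterior algebras on $2n$ generators of degree one. The specialization homomorphism
between them is injective in top degree, because $f_1$ is flat. So it is bijective, and the cohomology sheaves of $K_1$ are unramified at the generic point of $\bbP_k$.
Let $U\subset\bbP_R$ be the complement of the closure of the locus where they fail to be lisse on the generic fibre. By purity of the branch locus,
they extend from the generic fibre of $U$ to lisse sheaves on $U$. Hence the nearby cycles are lisse on $U_k$.

It follows that $\Delta(f^{(p)})$ is contained in the reduction of $\Delta_1$. The former is reduced of degree $d_0$, and the latter has degree $d_i\le d_0$.
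So $d_i=d_0$ and the two divisors coincide. In particular $\overline H_i$ meets $H^\tau$, and (c) shows that $\Delta_1\in H^\tau(R)\subset H_i(R)$.
Since $\delta_i$ is finite, $y'\in T_i(R)$. Since $T^\tau\to H^\tau$ is \'etale, $y^{(p)}$ lifts to a point $y_2\in T^\tau(R)$ over $\Delta_1$.
Let $Y_2$ be the corresponding complex manifold. We have obtained an $R$-point $(y_2,y')$ of the scheme $B$ in (d).
Denote by $K_2$ and $K'$ the two direct image complexes on $\bbP_R$.

\emph{Step 4: comparison.} The identity map of the underlying manifolds of $Y_1$ and $Y'$ gives an isomorphism $\theta\colon K_{1,\bbC}\to K'_\bbC$.
By \cite[\S6.1]{BBD} we may regard it as an isomorphism of \'etale complexes. Take its nearby cycles and compose with $\Fr^*$.
This gives an isomorphism $\Phi_k\colon K_{2,k}\to K'_k$. By (d) and proper base change, it extends to an isomorphism $\Phi\colon K_2\to K'$ over $R$.
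On global cohomology, $\Phi_\bbC$ is the composition
$$H^\bullet(Y_2)\simeq H^\bullet(Y_k^{(p)})\xrightarrow{\ \Fr^*\ }H^\bullet(Y_k)\simeq H^\bullet(Y_1)\xrightarrow{\ \theta\ }H^\bullet(Y').$$
All these maps are algebra isomorphisms, and $\theta$ is rational. So it remains to check that $\Phi_\bbC$ satisfies the conditions of Proposition \ref{prop_crit} on the fibres.

It suffices to do this at one point of each stratum. By (d) we can choose an $R$-point $z$ of the stratum. The specialization maps from the cohomology of the
fibres over $z_k$ to that of the fibres over $z_\bbC$ satisfy
$$\Phi_{z_\bbC}\circ\spc_2=\theta\circ\spc_1\circ\Fr^*,$$
and $\spc_2$ is an isomorphism. The maps $\spc_1$, $\spc_2$, $\Fr^*$ and $\theta$ are algebra homomorphisms, which gives condition (1).
The group $H^{2n}$ of a fibre has a basis dual to the irreducible components. Over $\bbC$ this basis spans the rational cohomology.
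In these bases $\spc_1$ and $\spc_2$ are transposed to the specialization of cycles, and $\Fr^*$ to the push-forward of cycles.
So all three are given by integer matrices that do not depend on $\ell$. This gives condition (2).

For condition (3), take $z$ in the open stratum, and let $A_1$, $A_2$ and $A'$ be the three fibres over $z$. They are proper over $R$, and $A_2$, $A'$ are abelian schemes after a choice of origins.
By (F5), $\theta$ comes from an isomorphism between the generic fibres of $A'$ and $A_1$. It extends to a morphism $A^\circ\to A_1$, where $A^\circ\subset A'$
is open and meets $A'_k$. Composing its reduction with $\Fr$ we get a rational map of abelian varieties, hence a morphism, $g\colon A'_k\to A_{2,k}$.
The restriction maps $H^1(A^\circ)\to H^1(A'_\bbC)$ and $H^1(A'_k)\to H^1(A^\circ_k)$ are injective, so $\Phi_{z_k}=g^*$ on $H^1$.

The local systems $\VV_2$ and $\VV'$ of $Y_2$ and $Y'$ are isomorphic over $\Lambda$, and $\VV'$ is absolutely irreducible by Lemma \ref{lem_irr}.
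So $\Hom(\VV_2,\VV')$ is one-dimensional. By the theorem of the fixed part it is spanned by a morphism of variations of Hodge structures.
Hence on $H^1$ we have $\Phi_{z_\bbC}=\lambda\gamma^*$, where $\lambda\in\Lambda$ and $\gamma\colon A'_\bbC\to A_{2,\bbC}$ is an isogeny.
Reducing modulo $p$ gives $g^*=\lambda\gamma_k^*$. Thus $2n\lambda$ is the trace of an element of $\mathrm{End}(A'_k)\otimes\bbQ$ on $H^1$.
This trace is a rational number independent of $\ell$. So $\lambda\in\bbQ$, and condition (3) holds.
\end{proof}

\subsection{Main result}

\begin{thm}\label{thm_main}
Let $X$ be a projective hyperk\"ahler manifold with $b_2(X)\ge5$. Then for all $r$ and $j$ every Hodge class in
$H^{2j}(X^r,\bbQ(j))$ is \'etale absolute.
\end{thm}
\begin{proof}
We first show that every $\sigma\in\Aut(\bbC)$ is good. By Lemma \ref{lem_def} we may assume for this purpose that $X$ is defined over a number field $E$.
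Then goodness depends only on the image of $\sigma$ in $\Gal(\Qbar/\bbQ)$. Let $\Sigma\subset\Gal(\Qbar/\bbQ)$ be the set of Frobenius elements covered by
Proposition \ref{prop_frob}. It is stable under conjugation, and it is dense by Chebotarev's theorem.

Fix $r$, $j$ and $\ell\in S$. Put $I=I^{r,j}(X)(j)$, and let $\Gamma$ be the image of $\Gal(\Qbar/E)$ in $\mathrm{GL}(I\otimes\bbQ_\ell)$. We claim that $\Gamma$ is finite.
This follows from \cite{IZ}, but here there is a short direct argument. If $\gamma\in\Gamma$ comes from $\Sigma$, its conjugacy class lies in the countable group $\mathrm{GL}(I)$.
So its centralizer in the compact group $\Gamma$ is open. Such elements are dense, hence the Lie algebra of $\Gamma$ is abelian. After enlarging $E$ we may assume that $\Gamma$ is abelian.

The Hodge-Tate comparison isomorphism \cite{Fa} is multiplicative, so it takes $I$ into the invariant classes in Hodge cohomology, which are of type $(j,j)$.
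Thus all Hodge-Tate weights of $I\otimes\bbQ_\ell$ vanish. We finish as in \cite{IZ}. The inertia groups above $\ell$ have finite image by Sen's theorem \cite{Se}.
The other inertia groups have finite image by local class field theory, and almost all of them act trivially. Finiteness of the class number now proves the claim.

Given $\sigma$, by density there is $\sigma'\in\Sigma$ such that $\sigma^{-1}\sigma'$ fixes $E$ and acts trivially on $I\otimes\Lambda$.
Then $\alpha^\sigma=\alpha^{\sigma'}$ for all $\alpha\in I$, so $\sigma$ is good.

We return to the given $X$. Since $S$ was arbitrary, all invariant classes on its powers are \'etale absolute.
The space $U=H^{2j}(X^r,\bbQ(j))$ is a representation of $\mathrm{SO}(V,q)$. So there are equivariant maps
$$U\xrightarrow{\ \iota\ }\bigoplus_\nu V(1)^{\otimes a_\nu}\xrightarrow{\ \pi\ }U,\qquad\pi\circ\iota=\mathrm{id}.$$
They commute with the Weil operator, so they are morphisms of Hodge structures. By the K\"unneth formula and Poincar\'e duality, $\pi$ is given
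by invariant classes on powers of $X$. Hence $\pi^\sigma$ is a morphism of rational Hodge structures. If $\alpha\in U$ is a Hodge class, then
$\iota(\alpha)^\sigma$ is a Hodge class by Theorem \ref{thm_andre}, and so is $\alpha^\sigma=\pi^\sigma(\iota(\alpha)^\sigma)$.
\end{proof}

\subsection{The Kuga-Satake embedding and the cohomology algebra}

\begin{cor}\label{cor_KS}
Let $Y$ be a product of abelian varieties and projective hyperk\"ahler manifolds with $b_2\ge5$. Then every Hodge class on $Y$ is
$\ell$-adically absolute for every prime $\ell$. In particular, this holds for the Kuga-Satake embedding of $H^\bullet(X,\bbQ)$ constructed in \cite{KSV}.
\end{cor}
\begin{proof}
Write $Y=\prod Y_\nu$. We may assume that the Hodge class $\alpha\ne0$ lies in one K\"unneth component $\bigotimes H^{k_\nu}(Y_\nu)$.
Then $\alpha\otimes\alpha$ lies in $\bigotimes H^{2k_\nu}(Y_\nu^2)$. Apply the maps $\iota$ and $\pi$ from the previous proof to each hyperk\"ahler factor.
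Theorem \ref{thm_andre} then shows that $\alpha\otimes\alpha$ is \'etale absolute. So $\alpha^\sigma\otimes\alpha^\sigma$ is a rational symmetric tensor of rank one,
say $c\,\gamma\otimes\gamma$ with $c\in\bbQ^\times$ and $\gamma$ rational. Since this tensor is a Hodge class, so is $\gamma$.
The number $c$ is a square in every $\bbQ_\ell$, so we may take $c=1$. Every $\ell$-adic component of $\alpha^\sigma$ then equals $\pm\gamma$.
\end{proof}

\begin{cor}\label{cor_ring}
Let $X$ be a projective hyperk\"ahler manifold with $b_2(X)\ge5$, and let $\sigma\in\Aut(\bbC)$. Then $H^\bullet(X,\bbQ)\simeq H^\bullet(X^\sigma,\bbQ)$
as graded algebras. Consequently $X$ and $X^\sigma$ have the same rational homotopy type.
\end{cor}
\begin{proof}
Trivialize the Tate twists by $2\pi i$. Conjugation then gives isomorphisms $I^{r,j}(X)\to I^{r,j}(X^\sigma)$. Let $\mathcal{T}$ be the $\bbQ$-scheme of graded linear
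isomorphisms $H^\bullet(X)\to H^\bullet(X^\sigma)$ that induce all of them. Its points are algebra isomorphisms, because the cup product and Poincar\'e duality are given by invariant classes.
Let $w(a)$ act on $H^k$ as $a^k$. Conjugation on $H^\bullet(X,\bbQ_\ell)$, composed with $w(\sqrt u)$ for a suitable $u\in\bbZ_\ell^\times$, is a point of $\mathcal{T}$.
A reductive group is the stabilizer of its invariant tensors, so $\mathcal{T}$ is a torsor under the image of $\mathrm{Spin}(V,q)$.

The quotient $\mathcal{T}/w(\pm1)$ is the $\mathrm{SO}(V,q)$-torsor of orientation preserving isometries from $(V,q)$ to $(H^2(X^\sigma,\bbQ),q^\sigma)$.
We have just seen that it has a point over every $\bbQ_\ell$. The form $q^\sigma$ is invariant and positive on an ample class, so it has the same signature as $q$.
By the Hasse-Minkowski theorem the quotient has a rational point. Lift it to a point $\vartheta$ of $\mathcal{T}$. Either $\vartheta$ is rational, or it is defined over a quadratic field
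$\bbQ(\sqrt a)$ and its Galois conjugate is $\vartheta\circ w(-1)$. In the latter case $\vartheta\circ w(\sqrt a)$ is a rational algebra isomorphism.
The last assertion holds because simply-connected compact K\"ahler manifolds are formal.
\end{proof}

\end{document}
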